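\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}\newcommand{\lql}{\overline{\Q}_\ell}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}\newcommand{\OO}{\mathrm O}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSO}{\mathrm{GSO}}\newcommand{\GSp}{\mathrm{GSp}}
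\newcommand{\Spin}{\mathrm{Spin}}\newcommand{\GSpin}{\mathrm{GSpin}}\newcommand{\GPin}{\mathrm{GPin}}
\newcommand{\UU}{\mathrm U}\newcommand{\Frob}{\mathrm{Frob}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Res}{\mathrm{Res}}\newcommand{\simil}{\mathrm{sim}}
\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}\newcommand{\fu}{\mathfrak u}\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}\newcommand{\Sbad}{S_{\mathrm{bad}}}\newcommand{\sesi}{\mathrm{ss}}
\DeclareMathOperator{\std}{std}\DeclareMathOperator{\spin}{spin}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rk}{rk}

\title[Galois representations for even orthogonal similitude groups]{Galois representations for even orthogonal similitude groups of arbitrary signature}
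\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach Galois representations to all regular $L$-algebraic cuspidal automorphic representations of all inner forms of the quasi-split groups $\GSO_{2n}^{E/F}$ over a totally real field $F$. They take values in the $L$-group and match the Satake parameters up to $\GSpin_{2n}$-conjugacy. There is no hypothesis at the finite places, and the group need not have discrete series. Kret and Shin proved this for quasi-split groups with discrete series, assuming a Steinberg component and regularity in the standard representation. We obtain the same statement for the inner forms of $\SO_{2n}^{E/F}$, with no ambiguity from the outer automorphism.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a connected reductive group over a number field $F$, let $\ell$ be a prime, and fix $\iota\colon\C\simeq\lql$. Buzzard and Gee \cite[Conj.~3.2.1]{BG} predict the following. As in \cite{KS}, we keep only the assertion about semisimple parts of Frobenius elements.

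\begin{conjecture}\label{conj}
For every $L$-algebraic cuspidal automorphic representation $\pi$ of $G(\A_F)$ there is a Galois representation $\rho_\pi\colon\Gal(\overline F/F)\to{}^LG(\lql)$ such that $\rho_\pi(\Frob_v)_{\sesi}$ is $\widehat G$-conjugate to the Satake parameter $\iota c(\pi_v)$ for almost all $v$.
\end{conjecture}

Suppose from now on that $F$ is totally real. For $\GL_n$ and regular $\pi$ the conjecture is proved in \cite{HLTT,Sch}. For classical groups one can pass to $\GL_n$ by \cite{Art13}, see \cite{Shi}. For $\SO_{2n}$ this gives the Frobenius classes only up to the outer automorphism, and for similitude groups it does not give the spin representations. Kret and Shin used Shimura varieties to treat $\GSp_{2n}$ \cite{KSsp} and $\GSO_{2n}$ \cite{KS} under local hypotheses. Ta\"\i bi \cite{Tai} treated Siegel modular forms of level one, and certain level one representations of $\SO_{4n}$, over $\Q$.

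Let $n\ge2$. Let $E$ be $F$ or a quadratic extension of $F$, of any signature, and let $\GSO_{2n}^{E/F}$ be the corresponding quasi-split form of $\GSO_{2n}$. Let $G$ be an inner twist of it, so that
$$
{}^LG=\GSpin_{2n}\rtimes\Gal(E/F).
$$
For a cuspidal representation $\pi$ of $G(\A_F)$ and a real place $y$, write $\nu_y=(a_0;a_1,\dots,a_n)$ for the infinitesimal character of $\pi_y$, in the coordinates of \S\ref{s:notation}. Our only hypothesis is the following.
\begin{itemize}[leftmargin=1in]
\item[\textbf{(L-reg)}] For every $y$, the $a_i$ are integers and $|a_1|,\dots,|a_n|$ are distinct.
\end{itemize}
It says that $\pi$ is regular and $L$-algebraic. It holds when $\pi|\simil|^{-n(n-1)/4}$ is cohomological, which is condition (L-coh) of \cite{KS}. Theorem~A of \cite{KS} proves Conjecture~\ref{conj} for quasi-split $G$ and $n\ge3$ under (L-coh) and three more conditions.
\begin{itemize}[leftmargin=1in]
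\item[\textbf{(disc-$\infty$)}] $E=F$ if $n$ is even, and $E$ is a CM field if $n$ is odd. Equivalently, $G$ has discrete series at all real places.
\item[\textbf{(St)}] Some finite component of $\pi$ is a character twist of the Steinberg representation.
\item[\textbf{(std-reg)}] For every $y$, none of $a_1,\dots,a_n$ is zero.
\end{itemize}
(The last one can be replaced by a hypothesis stated in \cite[\S6]{KS}.) We remove all three. Let $\Sbad(\pi)$ consist of $2$, the primes that ramify in $E$, and the primes above which $G$ or $\pi$ ramifies. Let $\theta$ be the outer automorphism of $\GSpin_{2n}$.

\begin{thmx}\label{thm:A}
Let $G$ be any inner twist of any $\GSO_{2n}^{E/F}$, and let $\pi$ be a cuspidal automorphic representation of $G(\A_F)$ satisfying (L-reg). For every $\ell$ and $\iota$ there is a semisimple Galois representation
$$
\rho_\pi\colon\Gal(\overline F/F)\to\GSpin_{2n}(\lql)\rtimes\Gal(E/F)
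$$
with the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item At every finite place $v$ not above $\Sbad(\pi)\cup\{\ell\}$, $\rho_\pi$ is unramified and $\rho_\pi(\Frob_v)_{\sesi}$ is $\GSpin_{2n}$-conjugate to $\iota c(\pi_v)$.
\item The spinor norm of $\rho_\pi$ corresponds to the central character of $\pi$.
\end{enumerate}
If $G$ is quasi-split and (std-reg) holds, then moreover:
\begin{enumerate}[label=(A\arabic*),start=3]
\item $\rho_\pi$ is de Rham above $\ell$, and each Hodge--Tate cocharacter is, up to $\theta$, the one predicted by \cite[Conj.~3.2.2]{BG}.
\item $\rho_\pi$ is odd: every complex conjugation has trace $-n$ on $\mathfrak{so}_{2n}$.
\end{enumerate}
\end{thmx}

Thus Conjecture~\ref{conj} holds for all regular $\pi$ on these groups. When (disc-$\infty$) fails, no inner form of $G$ has a Shimura variety. Examples are the split group $\GSO_{2n}$ for odd $n$, and the groups of signature $(2n-1,1)$ over $\Q$, whose locally symmetric spaces are hyperbolic manifolds. For $n=2$ this is the setting of $\GL_2$ over a quadratic extension of $F$ that is not totally real, studied in \cite{HST,Tay,Mok} and \cite[\S2.7]{BCGP}.

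We also remove the four hypotheses of \cite[Thm.~B]{KS} other than regularity, namely quasi-splitness and the conditions on the central character, a Steinberg place and the standard representation.

\begin{thmx}\label{thm:B}
Let $G^\flat$ be any inner twist of any $\SO_{2n}^{E/F}$, and let $\pi^\flat$ be a regular $L$-algebraic cuspidal automorphic representation of $G^\flat(\A_F)$. There is a semisimple Galois representation $\rho_{\pi^\flat}$ with values in $\SO_{2n}(\lql)\rtimes\Gal(E/F)$ which is unramified at each $v$ not above $\Sbad(\pi^\flat)\cup\{\ell\}$, with $\rho_{\pi^\flat}(\Frob_v)_{\sesi}$ conjugate to $\iota c(\pi^\flat_v)$ under $\SO_{2n}(\lql)$.
\end{thmx}

\begin{remark}
Some finer assertions of \cite[Thm.~A]{KS} are not extended here. We do not prove that $\rho_\pi$ is crystalline, we do not remove $\theta$ from (A3), and we do not prove (A3) or (A4) without (std-reg). The list of possible images and the uniqueness up to conjugacy in \emph{loc.~cit.} come from the regular unipotent element supplied by (St). In general (A1) determines the class of $\rho_\pi(\gamma)_{\sesi}$ for each $\gamma$. Under the hypotheses of \cite{KS}, their uniqueness statement shows that our $\rho_\pi$ is theirs.

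Like \cite{KS}, we rely on \cite{Art13} and \cite{MW}. Proofs of the results on which those books were conditional are given in the preprints \cite{AGIKMS,HD}.
\end{remark}

We now sketch the proof. Its outline is the one that Harris, Soudry and Taylor \cite{HST,Tay} used for $n=2$: transfer the quadratic twists of $\pi$ to $\GSp_{2n}$, where the weight becomes singular, construct Galois representations there by congruences, and compare the twists to get back to $G$. Each step needs a different argument for general $n$.

The only $\GSpin$-valued representations that we take from the literature are those of \cite[Thm.~A]{KS}. We first show that on a suitable definite orthogonal group, the forms which satisfy (std-reg) and are Steinberg at a place above $\ell$ are dense in the $\ell$-adic Hecke algebra. Density of supercuspidal forms is due to Emerton--Pa\v sk\=unas \cite{EP} and Fintzen--Shin \cite{FS}, and is used in \cite{FS} to remove a local hypothesis. The Steinberg representation is not singled out by a type, so we count its multiplicity by an Euler characteristic, asymptotically in the weight. Theta lifting to the definite group then handles holomorphic forms on symplectic similitude groups, and the congruences of Pilloni--Stroh \cite{PS} (see also \cite{GK}) handle their coherent cohomology.

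For the transfer to $\GSp_{2n}$ we cannot use a theta lift, which may vanish when $\pi$ is not tempered. We use the stabilization of the trace formula of $\GSp_{2n}$ twisted by the character of $E/F$. No multiplicity formula for similitude groups is needed. We show that the contribution of $\pi$ cannot cancel unless its Hecke eigenvalues also come from a symplectic group and smaller orthogonal groups, and we induct on $n$. The factors that appear need not be algebraic. For this reason, and to have a Shimura variety of Hodge type, we work over auxiliary CM extensions of $F$ and glue at the end.

\subsection*{Structure of the paper}
Section~\ref{s:notation} fixes notation and proves a lemma on limits of Galois representations. Sections~\ref{s:density} and~\ref{s:theta} treat definite orthogonal groups and holomorphic forms. Section~\ref{s:real} contains two lemmas on real Arthur packets, and Section~\ref{s:coherent} treats singular weights. Sections~\ref{s:transfer} and~\ref{s:separate} carry out the induction step. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{s:main} and~\ref{s:SO}.

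\section{Notation and preliminaries}\label{s:notation}

We use the following notation.
\begin{itemize}
\item We identify $\C$ with $\lql$ by $\iota$. We write $\Gamma_L$ for the absolute Galois group of $L$. Frobenius elements are geometric, and $q_v$ is the size of the residue field at $v$.
\item $\delta\colon\Gamma_F\to\{\pm1\}$ is the character of $E/F$, and $v_0$ is a fixed place of $F$ above $\ell$.
\item If $X$ is $\Sp_{2n}$ or a quasi-split $\SO_{2n}$, then $GX$ is its connected similitude group ($\Gm$ if $n=0$). If $X=\prod X_i$ is a product of such groups, then $G(X)\subset\prod GX_i$ is the subgroup on which all similitude factors agree. \emph{Scalars} in a dual group are the elements of the central $\Gm$ dual to $\simil$.
\item $L$-groups are formed with sufficiently large finite Galois groups. Galois representations are continuous and commute with the projection to that Galois group. The sign $\sim$ means conjugacy under the identity component.
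\item Two representations $\rho,\rho'$ are \emph{element-conjugate} if $\rho(\gamma)_{\sesi}\sim\rho'(\gamma)_{\sesi}$ for all $\gamma$. This is a closed condition on $\gamma$. Element-conjugate semisimple representations have the same kernel.
\end{itemize}

The dual group of $GX$ is $\GSpin_m$ with $m=2n+1$ or $2n$. We use the coordinates $(s_0;s_1,\dots,s_n)$ on its maximal torus that are dual to $\mathrm{diag}(t_1,\dots,t_n,t_0/t_1,\dots,t_0/t_n)$, as in \cite[\S2]{KS}. We write $\pr\colon\GSpin_m\to\SO_m$ for the projection, and $\std$ for the standard representation, whose eigenvalues are the $s_i^{\pm1}$ for $i\geq1$, together with $1$ if $m$ is odd. The spinor norm and the spin representation satisfy
$$
\cN=s_0^2s_1\cdots s_n,\qquad \Tr\spin=s_0\prod_{i\ge1}(1+s_i).
$$
The Weyl group of $\GSpin_{2n+1}$ is generated by the permutations and by
$$
\theta(s_0;s_1,\dots,s_n)=(s_0s_n;s_1,\dots,s_{n-1},s_n^{-1}).
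$$
On $\GSpin_{2n}$ let $D=s_0\prod_{i\ge1}(1-s_i)$ be the difference of the two half-spin characters. Then $D(\theta g)=D(-g)=-D(g)$. The centre $Z$ of $\GSpin_{2n}$ is an extension of $\{\pm1\}$ by the scalars, and $\theta(z)=\pr(z)z$ for $z\in Z$, where $\pr(z)=\pm1$ is viewed as a scalar.

Embed $\OO_{2n}$ in $\SO_{2n+1}$ by $g\mapsto\mathrm{diag}(g,\det g)$, and let $\GPin_{2n}\subset\GSpin_{2n+1}$ be its preimage. Choose a lift $\vartheta\in\GPin_{2n}$, of order two, of the reflection that induces $\theta$. This identifies $\GPin_{2n}$ with $\GSpin_{2n}\rtimes\langle\theta\rangle$ and gives an $L$-embedding
$$
\xi\colon{}^L\GSO_{2n}^{E/F}\to{}^L\GSp_{2n},\qquad \std\circ\,\xi=\std\oplus\,\delta .
$$

\begin{lemma}\label{lem:conj}
Let $g,g'\in\GSpin_{2n+1}$ be semisimple.
\begin{enumerate}[label=(\roman*)]
\item If $\std g\sim\std g'$ and $\cN g=\cN g'$, and if $\Tr\spin g'$ is a positive real multiple of $\Tr\spin g$, then $g$ and $g'$ are conjugate.
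\item Suppose that $g,g'$ are conjugate and lie in the same component of $\GPin_{2n}$. If it is the identity component, then $g'\sim g$ or $g'\sim\theta g$ in $\GPin_{2n}$, and $g'\sim g$ if $D(g')=D(g)$. If it is the other component, then $g'\sim g\sim-g$ in $\GPin_{2n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first two conditions give $g'\sim\pm g$. If the sign is negative then $\Tr\spin g=0$. So some $s_i$ is $-1$, and inverting it conjugates $g$ to $-g$.

(ii) In the identity component, compare Weyl groups. If $g'\sim\theta g$ and $D(g')=D(g)$, then $D(g)=0$, so some $s_i$ is $1$ and $\theta g\sim g$. In the other component, $\pr g$ and $\pr g'$ have the same eigenvalues. They are conjugate under $\OO_{2n}$, hence under $\SO_{2n}$ because $\pr g$ centralizes itself. Comparing spinor norms gives $g'\sim\pm g$. Finally $zgz^{-1}=-g$ for $z\in Z$ with $\pr z=-1$.
\end{proof}

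We will use three known facts without further reference.
\begin{itemize}
\item Two semisimple $\OO_m$-valued representations which are conjugate in $\GL_m$ are conjugate in $\OO_m$ \cite[Prop.~B.1]{KSsp}.
\item A regular $L$-algebraic cuspidal representation of $\GL_m(\A_F)$ has a semisimple Galois representation matching its Satake parameters above every prime $p\ne\ell$ above which it and $F$ are unramified \cite{HLTT,Sch}.
\item Let $G_1\subset G_2$ be reductive groups with the same derived group. Every cuspidal representation of $G_1$ occurs in the restriction of one of $G_2$, and every such restriction contains a cuspidal representation \cite{LS}. If $G_2/G_1$ is a split torus and the first representation is unramified above $p$, then so is a twist of the second by a character of finite order. Indeed a hyperspecial subgroup of $G_2$ acts on the vectors fixed by its intersection with $G_1$ through characters of the units of $G_2/G_1$, and these can be globalized.
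\end{itemize}

Let $\cK$ be the set of CM fields $K=F(\sqrt{-d})$ where $d$ is totally positive and is not a square in $F_{v_0}$. \emph{We fix $K\in\cK$ until \S\ref{s:main}.} The letter $w$ denotes a finite place of $K$ which is split over $F$, and $v$ is the place below it. These places have density one. The letter $p$ denotes a prime which is odd, different from $\ell$, and unramified in $K$.

Let $G$ be an inner twist of some $G(X)$, unramified above $p$. A \emph{family at $p$} is a collection $\fc=(c_v,\nu_y)$ of infinitesimal characters $\nu_y$ and of Satake parameters $c_v$, given for almost all $v$ including all $v|p$. Two families are identified if they agree at infinity, above $p$, and at almost all places. An automorphic representation $\pi$ that is unramified above $p$ has a family $\fc(\pi)$. We consider the following condition, which says nothing about $a_0$.
\begin{itemize}[leftmargin=1in]
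\item[\textbf{(int)}] For every $y$, the coordinates $a_1,\dots,a_n$ of $\nu_y$ are integers with distinct absolute values.
\end{itemize}
It allows a singular $\nu_y$ for $\GSp_{2n}$. A Hecke character $\chi$ of $K$ has an exponent $\chi_x\in\C$ at each embedding $x\colon K\to\C$. We say that $\chi$ is \emph{adapted} to $\fc$ if $\nu_y+\chi_x\cdot\simil$ is a cocharacter whenever $x$ lies above $y$.

\begin{definition}
A family $\fc$ at $p$ is \emph{Galois} if there are an adapted $\chi$, unramified above $p$, and a semisimple $\rho\colon\Gamma_K\to{}^LG(\lql)$ such that
\begin{equation}\label{eq:galois}
\rho\text{ is unramified at }w\quad\text{and}\quad\rho(\Frob_w)_{\sesi}\sim\chi(\varpi_w)\,c_v
\end{equation}
for almost all $w$, including all $w|p$. We say that $\pi$ is \emph{$K$-Galois} if its family at $p$ is Galois for every $p\notin\Sbad(\pi)$. We use the same word for the image of $\fc(\pi)$ under $\xi$.
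\end{definition}

\begin{lemma}\label{lem:formal}
\begin{enumerate}[label=(\roman*)]
\item If $\pi$ is $K$-Galois and $\chi$ is any adapted character, then a single $\rho$ satisfies \eqref{eq:galois} at every $w$ which lies above some $p\notin\Sbad(\pi)$ and at which $\chi$ is unramified. The same holds for $\xi\fc(\pi)$.
\item A quadratic character $\eta$ of $\Gamma_F$ lifts to a locally constant cocycle $\tilde\eta\colon\Gamma_F\to Z$, where $\Gamma_F$ acts through $\Gal(E/F)$. We can take $\tilde\eta$ unramified at any given finite set of places where $\eta$ and $\delta$ are unramified.
\item Twisting by a Hecke character of $\simil$, or by the automorphic character of $\GSO_{2n}^{E/F}$ defined by $\tilde\eta$, preserves Galois families at $p$ if the character is unramified above $p$.
\item Automorphic characters of $\Gm$, and those of $\GSO_2^{E/F}$ satisfying (int), are $K$-Galois.
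\end{enumerate}
\end{lemma}

\begin{proof}
(i) The ratio of two adapted characters is algebraic. So for each $p$ we may twist the given representation to make it correspond to $\chi$. By Chebotarev's theorem the resulting representations are element-conjugate.

(ii) A lift exists by Tate's theorem that $H^2(\Gamma_F,\C^\times)=0$. At a given place it differs from an unramified local lift by a scalar character of finite order. We correct this by a global character with the same restrictions to inertia.

(iii) Change $\chi$ in the first case, and multiply $\rho$ by $\tilde\eta$ in the second.

(iv) Let the central character be $t\mapsto t^{s_y}$ on the positive reals of $F_y$, and put $e_y=\sum_{i\ge1}a_i$, so that $s_y=2a_0+e_y$. The character $\prod_y(z_y\bar z_y)^{-s_y/2}(z_y/|z_y|)^{e_y}$ is trivial on a subgroup of finite index of the units of $K$. Hence it is the infinity type of a Hecke character $\chi$, which is adapted and which we can take unramified above $p$. The classes $\chi(\varpi_w)c_v$ are those of an algebraic Hecke character of the torus over $K$, and class field theory applies.
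\end{proof}

Let $\widehat G$ be a split connected reductive group over $\Q$, and let $S$ be a finite set of primes. Let $\T$ be a commutative $\Z_\ell$-algebra with given elements $t_{r,w}$, indexed by the representations $r$ of $\widehat G$ and the places $w$ not above $S$. An \emph{eigensystem} is a homomorphism $x$ from $\T$ to the ring of integers of a finite extension of $\Q_\ell$ in $\lql$. Call it \emph{Galois} if some semisimple $\rho\colon\Gamma_K\to\widehat G(\lql)$ is unramified at all these $w$ and has $\Tr r\rho(\Frob_w)=x(t_{r,w})$. Call it a \emph{limit} of $(x_i)_{i\in I}$ if it is continuous for the coarsest topology on $\T$ that makes all $x_i$ continuous.

\begin{lemma}\label{lem:limit}
A limit of Galois eigensystems is Galois.
\end{lemma}

\begin{proof}
Let $\rho_i$ belong to $x_i\colon\T\to\mathcal O_i$, and let $\overline\T$ be the closure of the image of $\T$ in $\prod\mathcal O_i$. The limit $x$ extends continuously to $\overline\T$. Let $\Gamma$ be the largest quotient of $\Gamma_K$ that is unramified at all the $w$. Their Frobenius elements are dense in $\Gamma$, so $\gamma\mapsto(\Tr r\rho_i(\gamma))_i$ is a continuous map $\Gamma\to\overline\T$.

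Let $R\subset\prod_i\lql$ be generated over $\overline\T[1/\ell]$ by the elements $(f(\rho_i(\gamma_1),\dots,\rho_i(\gamma_m)))_i$, for $f\in\Q[\widehat G^m]^{\widehat G}$ and $\gamma_j\in\Gamma$. For a faithful $r$, the ring $\Q[\widehat G^m]^{\widehat G}$ is finite over the subring generated by the traces in $r$ of words in the variables and their inverses \cite{Vin}. So $R$ is integral over $\overline\T[1/\ell]$, and $x$ extends to $R\to\lql$. This gives a $\widehat G$-pseudocharacter of the abstract group $\Gamma$, which comes from a semisimple homomorphism $\rho$ by \cite[Prop.~11.7]{Laf}, \cite[Thm.~4.5]{BHKT}. The representation $r\rho$ is semisimple and its trace is continuous, so $\rho$ is continuous.
\end{proof}

\section{Density of Steinberg forms on a definite orthogonal group}\label{s:density}

Let $k\equiv1\pmod4$ with $k\ge5$. Let $V$ be the quadratic space $\langle1,\dots,1,d\rangle$ of dimension $2k$, where $K=F(\sqrt{-d})$, and put $H=\GSO(V)$. A sum of eight squares is split at every finite place. So $H$ is an inner form of $\GSO_{2k}^{K/F}$ which is quasi-split at all finite places, and $H(F_y)=\R_{>0}\cdot\SO(2k)$. Note that $\GSO_{2k}^{K/F}$ satisfies (disc-$\infty$), and that the half sum of its positive roots is integral. Fix an integer $m$.

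\begin{proposition}\label{prop:definite}
Let $\sigma$ be an automorphic representation of $H(\A_F)$ such that $\sigma_\infty$ is algebraic, with central character $z\mapsto z^m$ at each real place. Then $\sigma$ is $K$-Galois, with $\chi=1$.
\end{proposition}

Let $J$ be the image of $\Spin(V)(F\otimes\Q_\ell)$ in $\SO(V)(F\otimes\Q_\ell)$, and let $e$ be its dimension over $\Q_\ell$. Fix a Haar measure on $J$. For a compact open $Q\subset J$ put $\Lambda(Q)=\Z_\ell[[Q]]$. This is a noetherian domain if $Q$ is uniform. For a finitely generated $\Lambda(Q)$-module $M$ put
$$
\rk M=\vol(Q_1)\cdot\mathrm{rank}_{\Lambda(Q_1)}M,
$$
which does not depend on the uniform open subgroup $Q_1\subset Q$.

Let $L/\Q_\ell$ be a finite extension splitting $\Res_{F/\Q}H$. By a \emph{weight} we mean an irreducible representation $W$ of $\Res_{F/\Q}H$ over $L$ with central character $N_{F/\Q}^{-m}$. Call it \emph{std-regular} if the last coordinate of its highest weight for $\SO(V)$ is nonzero at every embedding of $F$. Let $A_B=\prod\mathrm{End}(W)$, the product over the std-regular weights all of whose highest weight coordinates are bounded by $B$. We let $J$ act by left multiplication. Weyl's dimension formula gives $\dim A_B\ge cB^e$ for some $c>0$ and all large $B$. The next lemma is an approximation theorem in the weight aspect. Compare \cite{Fu}, where sharper bounds are proved for products of $\mathrm{SL}_2$.

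\begin{lemma}\label{lem:approx}
Suppose that $Q$ has no nontrivial finite normal subgroup. For every finitely generated $\Lambda(Q)$-module $M$,
$$
\lim_{B\to\infty}\frac{\dim\Hom_{\Lambda(Q)}(M,A_B)}{\dim A_B}=\frac{\rk M}{\vol(Q)}.
$$
\end{lemma}

\begin{proof}
The Lie algebra of $J$ is a product of isotropic simple algebras, so it has a basis of nilpotent elements. After scaling the basis by a power of $\ell$, the exponentials $g_1,\dots,g_e$ form an ordered basis of a uniform open subgroup $Q_0$. Put $b_i=g_i-1$. As $g_i$ is unipotent, $b_i^{c'B}=0$ in $A_B$ for some integer $c'$ independent of $B$.

We claim that each nonzero $x\in\Lambda(Q_0)$ has kernel of dimension $O(B^{e-1})$ on $A_B$. We may assume that $\ell\nmid x$. The graded ring of $\Lambda(Q_0)/\ell$ for its maximal ideal is the polynomial ring $\mathbb F_\ell[b_1,\dots,b_e]$ \cite[Thm.~7.24]{DDMS}. Let $b^\beta$ be the leading monomial of the symbol of $x$, for some monomial order. Let $\mathcal B$ be the set of ordered monomials $b^\alpha$ with $\alpha_i<\beta_i$ for some $i$. These span the graded ring modulo the symbol. By successive approximation, $x\Lambda(Q_0)+\Z_\ell\mathcal B$ is dense in $\Lambda(Q_0)$. The weights are absolutely irreducible and pairwise distinct on $Q_0$, so $\Lambda(Q_0)\otimes L\to A_B$ is onto. Hence $A_B/xA_B$ is spanned by $\mathcal B$. Only $O(B^{e-1})$ elements of $\mathcal B$ are nonzero in $A_B$, which proves the claim.

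Choose a uniform $Q_1\subset Q_0\cap Q$ which is open and normal in $Q$, and write $\Lambda=\Lambda(Q)$. If $M$ is torsion over $\Lambda(Q_1)$, it is a quotient of a finite sum of modules $\Lambda/\Lambda x$ with $0\ne x\in\Lambda(Q_1)$. The lemma then follows from the claim.

In general, $\Lambda/\ell$ is a prime ring by \cite[Thm.~A]{AB}, and hence so is $\Lambda$. Inverting the nonzero elements of $\Lambda(Q_1)$ therefore gives a simple artinian ring, over which modules are classified by their length. Put $h=[Q:Q_1]$ and $r=\mathrm{rank}_{\Lambda(Q_1)}M$. Then $M^h$ and $\Lambda^r$ have isomorphic localizations. Clearing denominators gives maps $M^h\to\Lambda^r$ and $\Lambda^r\to M^h$ with torsion cokernels. By left exactness of $\Hom$ and the torsion case,
$$
h\dim\Hom_\Lambda(M,A_B)=r\dim A_B+O(B^{e-1}).\qedhere
$$
\end{proof}

Fix $\sigma$ as in Proposition~\ref{prop:definite} and put $S=\Sbad(\sigma)\cup\{\ell\}$. Choose a compact open $U\subset H(\A_F^{\infty,\ell})$, hyperspecial outside $S$, and a compact open subgroup $Z'$ of the centre $(F\otimes\Q_\ell)^\times$, such that $\sigma$ has vectors fixed by $UZ'$ and $-1\notin N_{F/\Q}(Z')$. Let $C$ be the module of continuous functions
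$$
f\colon H(F)\backslash H(\A_F^\infty)/U\to\Z_\ell,\qquad f(hz)=N_{F/\Q}(z)^mf(h)\quad(z\in Z').
$$
Arithmetic subgroups of $H$ are finite modulo the centre, and units of $F$ in $Z'$ have norm one. So for small $Q$, the module $C$ is a finite sum of copies of $C(Q,\Z_\ell)$, and $P=\Hom(C,\Z_\ell)$ is finite free over $\Lambda(Q)$. For a weight $W$, the space $M(W)$ of $J$-smooth vectors in $C\otimes W$ is a space of algebraic modular forms. Over $\lql$ it is the sum, with multiplicities, of the $(\sigma'^\infty)^{UZ'}$ for the automorphic $\sigma'$ with $\sigma'_\infty\simeq W^\vee$.

Let $\T$ be the spherical Hecke algebra over $\Z_\ell$ at the places outside $S$ that split in $K$. By the Satake isomorphism \cite[\S8]{Gro} it has elements $t_{r,w}$ acting on each $\sigma'$ by $\Tr r(c(\sigma'_v))$. A \emph{Steinberg point} is the eigensystem of a $\sigma'$ which occurs in $M(W)$ for a std-regular $W$, and for which $\sigma'_{v_0}$ is a character twist of the Steinberg representation.

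\begin{lemma}\label{lem:dense}
The eigensystem of $\sigma$ is a limit of Steinberg points.
\end{lemma}

\begin{proof}
Let $\overline\T$ be the closure of the image of $\T$ in the compact ring $\mathrm{End}_{\Lambda(Q)}(P)$, for a small $Q$. Every eigensystem in any $M(W)$ extends continuously to $\overline\T$. By compactness it suffices to show that an element $t\in\overline\T$ which vanishes at all Steinberg points is zero.

Put $J_0=\Spin(V)(F_{v_0})$, and let $Q'$ be a torsion-free compact open subgroup in the factors of $J$ away from $v_0$. For std-regular $W$, the representation $N=tM(W)^{Q'}$ of $J_0$ is admissible and is a sum of irreducible unitary representations. It does not contain the Steinberg representation. Indeed that representation extends to $H(F_{v_0})$, and the cokernel of $J_0\to H(F_{v_0})$ is abelian, so any $\sigma'$ containing it gives a Steinberg point. Nor does $N$ contain the trivial representation, since strong approximation would then force $\dim W=1$. By Casselman's theorem \cite[Thm.~2$'$]{Kot88}, the Euler--Poincar\'e function of $J_0$ has trace zero on $N$. That is,
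\begin{equation}\label{eq:EP}
\sum_{\mathcal F}(-1)^{\dim\mathcal F}\dim t(C\otimes W)^{Q_{\mathcal F}}=0.
\end{equation}
Here $\mathcal F$ runs over the faces of a chamber of the building, and $Q_{\mathcal F}$ is the product of $Q'$ and the image in $J$ of the stabilizer of $\mathcal F$ in $J_0$.

A finite normal subgroup of $Q_{\mathcal F}$ centralizes an open subgroup, so it lies in the centre $\{\pm1\}$ of $\SO(V)(F_{v_0})$. The spinor norm of $-1$ is $d$, which is not a square in $F_{v_0}$. So the subgroup is trivial, and Lemma~\ref{lem:approx} applies to $Q_{\mathcal F}$. We have $(C\otimes W)^{Q_{\mathcal F}}=\Hom_{\Lambda(Q_{\mathcal F})}(P,W)$, and the kernel of $t$ on it is $\Hom_{\Lambda(Q_{\mathcal F})}(P/tP,W)$. Multiply \eqref{eq:EP} by $\dim W$, sum over the factors of $A_B$, divide by $\dim A_B$, and let $B\to\infty$. We get
$$
\rk(tP)\cdot\sum_{\mathcal F}(-1)^{\dim\mathcal F}\vol(Q_{\mathcal F})^{-1}=0.
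$$
The sum is nonzero, because the Euler--Poincar\'e measure of $J_0$ is nonzero (Serre, see \cite[\S1]{Kot88}). So $tP$ is a torsion submodule of a free module, and $t=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:definite}]
By Lemmas~\ref{lem:limit} and~\ref{lem:dense} it suffices to show that each Steinberg point is Galois. Let it come from $\sigma'$. By Lemma~\ref{lem:formal}(i) we may work at one prime $p\notin S$ at a time. After a twist of finite order as in Lemma~\ref{lem:formal}(iii), we may assume that $\sigma'_{v_0}$ is an unramified twist of the Steinberg representation. By \cite[Prop.~6.3]{KSsp} there is then a cuspidal representation of $\GSO_{2k}^{K/F}(\A_F)$ with the same unramified components as $\sigma'$, which is cohomological for the same weight and satisfies (St). It satisfies (std-reg), and also (L-coh) since $k(k-1)/4\in\Z$. Now apply \cite[Thm.~A, (A1)]{KS} and restrict to $\Gamma_K$.
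\end{proof}

\section{Holomorphic forms on $\GSp_{2a}$}\label{s:theta}

\begin{proposition}\label{prop:hol}
Let $a\ge1$, and let $\tau$ be a cuspidal representation of $\GSp_{2a}(\A_F)$ whose central character $\omega_\tau$ has finite order. Suppose that $\tau$ is generated by a holomorphic form of even, parallel, scalar weight $\kappa\ge4a+5$. Then $\tau$ is $K$-Galois, with $\chi=|\cdot|^{a(a+1)/4}$.
\end{proposition}

\begin{proof}
Fix $p\notin\Sbad(\tau)$. Put $k=4a+5$ and $j=k-a-1$, and let $V$ and $H$ be as in \S\ref{s:density}.

\emph{Step 1: the theta lift.} Let $\omega$ be the Weil representation of $\Sp_{2a}\times\OO(V)$ on the Schwartz space of $V^a$, for the standard additive character or its inverse. We take the one for which holomorphic forms pair with $\omega$ at infinity. Extend $\omega$ to the pairs $(g,h)$ with equal similitude $\lambda$, by letting $(\mathrm{diag}(1_a,\lambda1_a),h)$ send $\varphi(x)$ to $|\lambda|^{-ak/2}\varphi(h^{-1}x)$ \cite{Rob}. For $f\in\tau$, the integral
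$$
\Theta(f,\varphi)(h)=\int_{\Sp_{2a}(F)\backslash\Sp_{2a}(\A_F)}\ \sum_{x\in V^a}(\omega(g_1g,h)\varphi)(x)\,f(g_1g)\,dg_1,\qquad\simil(g)=\simil(h),
$$
is an automorphic form on $H$ with central character $\omega_\tau\chi_{K/F}^a$.

It is nonzero for some $f$ and $\varphi$ that are spherical above $p$. To see this, translate a holomorphic vector away from $p$ so that its restriction to $\Sp_{2a}(\A_F)$ is nonzero, and apply Rallis's inner product formula \cite[\S2]{Li92}. Since $k>2a+2$, the unramified Euler product in that formula converges absolutely. At each remaining finite place the local integral is not identically zero, because the pair is in the stable range \cite{Li89}. At a real place it is nonzero by Schur orthogonality, because the holomorphic discrete series of weight $\kappa\ge k$ occurs in the correspondence with $\OO(2k)$ \cite{KaV}.

Let $\sigma$ be an irreducible constituent of the lift that is unramified above $p$. Then $\sigma|\simil|^{a/2}$ satisfies the hypothesis of Proposition~\ref{prop:definite} with $m=a$. So there is $\rho'\colon\Gamma_K\to\GSpin_{2k}$ with $\rho'(\Frob_w)_{\sesi}\sim q_v^{-a/2}c(\sigma_v)$ for almost all $w$, including those above $p$.

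\emph{Step 2: Satake parameters.} At such a place $V$ is split, and there is a nonzero equivariant map $\omega_v\to\tau_v^\vee\otimes\sigma_v$. By \cite{Ral},
\begin{equation}\label{eq:rallis}
\std c(\sigma_v)\sim\std c(\tau_v)\oplus\mathrm{diag}(q_v^j,q_v^{j-1},\dots,q_v^{-j}).
\end{equation}
We claim that $\Tr\spin c(\sigma_v)$ is a positive multiple of $\Tr\spin c(\tau_v)$. The Jacquet module of $\omega_v$ for the Siegel parabolic subgroup is a representation of $\GL_a\times H$ on functions on the set of $x\in V^a$ with isotropic span. Filter it by the dimension $r$ of the span. By \cite[Thm.~2.8]{Kud}, the $r$th piece of the normalized module is parabolically induced from
$$
(\GL_{a-r}\times\GL_r)\times(\GL_r\times\GSO_{2k-2r}).
$$
The two factors $\GL_r$ act by the regular representation, and the other factors act by positive characters. Kudla treats isometry groups. The additional element $\mathrm{diag}(1_k,\lambda1_k)$ of $H$ fixes the standard isotropic vectors, so by the formula in Step~1 it also acts by a positive scalar. Comparing supercuspidal supports, we find representatives
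$$
c(\tau_v)=(s_0;s_1,\dots,s_r,*,\dots,*),\qquad c(\sigma_v)=(s_0*;s_1,\dots,s_r,*,\dots,*)
$$
in which each $*$ is a positive real number. The claim follows from the formula for $\Tr\spin$.

\emph{Step 3: descent.} The transfer of $\tau|_{\Sp_{2a}}$ to $\GL_{2a+1}$ \cite[Thm.~1.5.2]{Art13} is an isobaric sum of regular $L$-algebraic cuspidal representations. Let $r_\tau$ be its Galois representation, restricted to $\Gamma_K$. The number $e_0=(a(a-1)+j(j+1))/4$ is an integer. So the cyclotomic character gives a homomorphism $\epsilon\colon\Gamma_K\to\GSpin_{2j+1}$ with
$$
\epsilon(\Frob_w)=(q_v^{e_0};q_v^{-1},\dots,q_v^{-j}),\qquad\cN\epsilon(\Frob_w)=q_v^{a(a-1)/2}.
$$
By \eqref{eq:rallis}, $\std\rho'\simeq r_\tau\oplus\std\epsilon$. Hence the symplectic constituents of the self-dual representation $r_\tau$ have even multiplicity, and $r_\tau$ is orthogonal, of determinant one. After conjugation, $\pr\rho'$ is therefore the orthogonal sum of $r_\tau$ and $\pr\epsilon$. We can conjugate inside $\SO_{2k}$, as the two blocks have odd size. Then $\rho'=\rho\cdot\epsilon$ for a homomorphism $\rho\colon\Gamma_K\to\GSpin_{2a+1}$.

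The elements $\rho(\Frob_w)_{\sesi}$ and $q_v^{-a(a+1)/4}c(\tau_v)$ have the same eigenvalues in $\std$ and the same spinor norm. Also $\Tr\spin\rho'=2\Tr\spin\rho\cdot\Tr\spin\epsilon$, and the last factor is positive at $\Frob_w$. By Step~2 and Lemma~\ref{lem:conj}(i) the two elements are conjugate.
\end{proof}

\section{Arthur packets at the real places}\label{s:real}

Let $X$ be $\Sp_{2n}$ or $\SO_{2n}^{E/F}$, and let $\pi$ be a cuspidal representation of $GX(\A_F)$ satisfying (int). Let $\psi=\boxplus\,\Pi_i[d_i]$ be the Arthur parameter of a cuspidal constituent of its restriction to $X$ \cite[Thm.~1.5.2]{Art13}. We call it the parameter of $\pi$, and we also view it as an isobaric representation. Every constituent of $\pi_y|_{X(F_y)}$ is conjugate under $GX(F_y)$ to a member of the packet of $\psi_y$. For $X=\SO_{2n}^{E/F}$ we regard packets as $\theta$-stable sets of representations.

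For $t\in\frac12\Z_{>0}$ let $I_t$ be the representation of $W_\R$ induced from $(z/|z|)^{2t}$. Each $\Pi_{i,y}$ is unitary and generic. So $\psi_y$ is a sum of terms $\phi|\cdot|^s[d]$ with $\phi\in\{1,\mathrm{sgn},I_t\}$ and $|\mathrm{Re}\,s|<1/2$. Condition (int) forces $2s\in\Z$, hence $s=0$. In the infinitesimal character of $\psi_y$, a nonzero integer occurs at most once and $0$ occurs at most three times. It follows that
\begin{equation}\label{eq:psi}
\psi_y=\bigoplus_jI_{t_j}[d_j]\oplus\psi_u,\qquad\psi_u=\bigoplus_i\varepsilon_i[2k_i-1],\qquad\varepsilon_i\in\{1,\mathrm{sgn}\}.
\end{equation}
The segments with centre $t_j$ and length $d_j$ are disjoint sets of nonnegative integers, and at most one $k_i$ exceeds $1$. The sum $\psi_u$ has one or three terms if $X$ is symplectic, and none or two if $X$ is orthogonal. We consider the following condition on $\pi$.
\begin{itemize}[leftmargin=1in]
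\item[\textbf{(sgn)}] If $X$ is symplectic: at each $y$ where $\psi_u$ has three terms, $\psi_u=\varepsilon[2k-1]\oplus1\oplus\mathrm{sgn}$. If $X$ is orthogonal: at each $y$ where $\psi_u\ne0$, we have $\psi_u=\varepsilon[2k-1]\oplus\delta_y\mathrm{sgn}$.
\end{itemize}
In the orthogonal case, twisting $\pi$ by $\tilde\eta$ twists $\psi$ by $\eta$. So (sgn) holds for a twist by any $\eta$ with suitable signs at infinity.

We recall the description of the packets. By \cite{MR20,MR18}, each member of the packet of \eqref{eq:psi} is a constituent of a module $\mathcal L(Y)$ cohomologically induced from a parabolic subalgebra $\fq=\fl+\fu$ stable under the Cartan involution. Its Levi subgroup is
$$
L=\prod_j\UU(p_j,q_j)\times X_0,\qquad p_j+q_j=d_j,
$$
with the factors ordered by decreasing $t_j$, and with $X_0$ of the same type as $X$. The module $Y$ is the product of a unitary character and a member $\pi_u$ of the packet of $\psi_u\otimes\mathrm{sgn}^{\sum d_j}$ on $X_0$. By \cite{Moe}, $\pi_u$ is a theta lift of a member of the packet obtained by removing the largest term. Thus $\pi_u$ is a character if $\psi_u$ has at most two terms. If $X$ is symplectic and (sgn) holds, the remaining case is the parameter $\mathrm{sgn}[2k-1]\oplus1\oplus\mathrm{sgn}$. Then $\pi_u$ is a lift from $\OO(2,0)$ or $\OO(0,2)$, so it is a highest or lowest weight module.

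In our situation the infinitesimal character $\Lambda$ of $\mathcal L(Y)$ is positive on every root of $\fu$, except that it may vanish on one long root of $\Sp_{2n}$. So the induction is in the weakly good range. Hence $\mathcal L(Y)$ is irreducible or zero, and the other derived functors vanish \cite[Thm.~0.50]{KV}.

For $\Sp_{2n}(\R)$, write $K_\infty=\UU(n)$ and $\fp=\fp^+\oplus\fp^-$ as usual.

\begin{lemma}\label{lem:pcoh}
Suppose that $X=\Sp_{2n}$ and that $\pi$ satisfies (int) and (sgn). Every constituent $M$ of $\pi_y|_{X(F_y)}$ has $H^*(\fp^-,M)\ne0$. The element $-1$ acts on $M$ by $(-1)^{a_1+\dots+a_n+n(n+1)/2}$.
\end{lemma}

\begin{proof}
Write $\lambda_{-1}=\sum(-1)^i\bigwedge^i$. The virtual $K_\infty$-module $I(M)=M\otimes\lambda_{-1}\fp^+$ is the Euler characteristic of $H^*(\fp^-,M)$. Up to a twist it is the Dirac index of $M$. We show that it is nonzero. Exchanging $\fp^+$ and $\fp^-$ changes it only by a sign and a character, so we may assume that $M=\mathcal L(Y)$.

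The analogous module $I(Y)=Y\otimes\lambda_{-1}(\fl\cap\fp^+)$ is nonzero. Indeed the weights of the centre of $K_\infty$ on $Y$ are bounded on one side, and the extreme term cannot cancel. By the Blattner formula \cite[Thm.~5.64]{KV}, $M|_{K_\infty}$ is the Borel--Weil--Bott induction from $L\cap K_\infty$ of $Y\otimes\det(\fu\cap\fp)\otimes\mathrm{Sym}(\fu\cap\fp)$. As a representation of $L\cap K_\infty$,
$$
\fp^+=(\fl\cap\fp^+)\oplus(\fu\cap\fp^+)\oplus(\fu\cap\fp^-)^\vee.
$$
Hence $I(M)$ is, up to sign, the induction of $I(Y)\otimes\det(\fu\cap\fp^+)$. Let $\rho_n$ be the half sum of the roots in $\fp^+$. By the Casselman--Osborne theorem for $L$, each term of $I(Y)$ contributes a $K_\infty$-parameter $s\Lambda+\rho_n$, where $s$ is in the Weyl group of $\fl$ and the parameter is dominant and regular for $L\cap K_\infty$. Compact roots are short and orthogonal to $\rho_n$, so the parameter is also positive on the compact roots of $\fu$. Thus distinct terms of $I(Y)$ induce distinct nonzero $K_\infty$-types, and $I(M)\ne0$.

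The coordinates of the highest weight of such a $K_\infty$-type have the same sum as those of $s\Lambda+\rho_n$. Since $-1$ acts trivially on $\fp^+$, this gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:fund}
Suppose that $X$ is the split $\SO_{2n}$. A nonzero finite sum of characters of $GX(F_y)$-conjugates of members of the packet of \eqref{eq:psi} does not vanish identically on the regular elements of a fundamental Cartan subgroup of $X(F_y)$.
\end{lemma}

\begin{proof}
Each summand is induced in the good range from a character of some $L$ as above. Let $K_\C$ be the complexified maximal compact subgroup. Let $\mathcal Y$ be the smooth closed variety of Borel subalgebras contained in a $K_\C$-conjugate of $\fq$. By Zuckerman's character formula for $L$ \cite[Prop.~9.4.16]{Vog} and induction in stages, the summand is
$$
\sum_{O\subset\mathcal Y}(-1)^{\dim\mathcal Y-\dim O}M_O,
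$$
where $O$ runs over the $K_\C$-orbits and $M_O$ is a standard module attached to $O$. There is at least one closed orbit in $\mathcal Y$. The standard modules attached to closed orbits are those of the fundamental Cartan subgroup.

For closed $O$, the number $\dim\mathcal Y-\dim O$ depends only on the signatures of the factors of $L$. These are determined by $O$ and the fixed integers $d_j$: they are the multiplicities of the eigenvalues of the Cartan involution on the steps of the isotropic flag. (If $\sum d_j=n$ there are two choices for the last step, and they give the same multiplicities.) So a standard module of the fundamental Cartan subgroup has the same sign in all summands in which it occurs, and some such module survives in the sum. The characters of these standard modules are linearly independent on the fundamental Cartan subgroup. All other standard characters vanish there, being induced from parabolic subgroups that contain no conjugate of it.
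\end{proof}

\section{Forms of singular weight on $\GSp_{2a}$}\label{s:coherent}

We need a Shimura variety of Hodge type that carries the full Hecke algebra of $\GSp_{2a}(F_v)$. We enlarge the centre by $K^\times$, following \cite[\S6]{Del}. Put
$$
G_2=(\GSp_{2a}\times\Res_{K/F}\Gm)/\{(t,t^{-1})\},\qquad\mu(g,z)=\simil(g)z\bar z,\qquad G_1=\ker\mu.
$$
Let $G'\subset\Res_{F/\Q}G_2$ be the connected subgroup on which $\mu$ takes values in $\mathbb G_{\mathrm m,\Q}$. It acts faithfully on $F^{2a}\otimes_FK$ by similitudes of the alternating form $\Tr_{K/\Q}(\langle u,u'\rangle z\bar z')$. The usual Hodge structure on the factor $\GSp_{2a}$ therefore defines a Shimura datum of Hodge type for $G'$. The determinant $\omega$ of its Hodge bundle has parallel scalar weight $2$, and the central circles $z_y\bar z_y=1$ act trivially on its fibre.

We use the following result for a Shimura variety of Hodge type, with a sufficiently small level $U$ that is hyperspecial outside a finite set $S\ni\ell$.

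\begin{theorem}[Pilloni--Stroh, Scholze]\label{thm:PS}
Let $j_0\ge1$. Every eigensystem of the spherical Hecke algebra outside $S$ in the coherent cohomology of the subcanonical extension of an automorphic vector bundle is a limit of eigensystems of holomorphic cusp forms of weight $\omega^j$, where $j$ is a positive multiple of $j_0$, the level away from $\ell$ is $U^\ell$, and the level at $\ell$ is arbitrary.
\end{theorem}

The main theorem of \cite[\S3]{PS} gives this with cusp forms of regular weight. These contribute to completed cohomology with compact support, so \cite[Thm.~IV.3.1]{Sch} allows us to restrict the weights as stated.

\begin{proposition}\label{prop:sing}
Every cuspidal representation $\tau$ of $\GSp_{2a}(\A_F)$ satisfying (int) and (sgn) is $K$-Galois.
\end{proposition}

\begin{proof}
We may assume that $a\ge1$. Fix $p\notin\Sbad(\tau)$. The cuspidal representations of $G_2$ are the pairs $(\tau,\chi_0)$, where $\chi_0$ is a Hecke character of $K$ extending $\omega_\tau$. Choose such a $\chi_0$ unramified above $p$, and put
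$$
\chi=\chi_0^{-1}|\cdot|^{a(a+1)/4}.
$$
Write $\chi_{0,y}(z)=(z\bar z)^{s/2}(z/|z|)^e$. Then $s=2a_0+\sum_{i\ge1}a_i$, and $e\equiv\sum_{i\ge1}a_i+a(a+1)/2\pmod2$ by Lemma~\ref{lem:pcoh}. So $a_0-(s\pm e)/2+a(a+1)/4$ is an integer, and $\chi$ is adapted.

A place $w$ gives an isomorphism $\GSp_{2a}(F_v)\simeq G_1(F_v)$, sending $g$ to $(g,z)$ with $z_w=\simil(g)^{-1}$ and $z_{\bar w}=1$. Under it, $(\tau,\chi_0)$ restricts to $\tau_v\otimes(\chi_{0,w}^{-1}\circ\simil)$. Let $\T$ be the spherical Hecke algebra of $G_1$ over $\Z_\ell$ at the split places outside a large finite set $S$, with $\ell\in S$ and $p\notin S$. By \cite[\S8]{Gro} it has elements $t_{r,w}$ which act on any pair $(\tau,\chi_0)$ by $\Tr r(\chi(\varpi_w)c(\tau_v))$.

Translate a form in $(\tau,\chi_0)$ away from $p$ and restrict it to $G'(\A)$. We get a cuspidal representation of $G'$ with the same eigensystem $x$, unramified outside $S$ if $S$ is large. By Lemma~\ref{lem:pcoh} its infinite component has nonzero $\fp^-$-cohomology. After a twist by a power of $|\mu|$, which does not change $x$, the centralizer of the Hodge structure acts algebraically on this cohomology. By \cite[Thm.~2.7]{Har}, $x$ then occurs in the coherent cohomology of a subcanonical extension.

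By Theorem~\ref{thm:PS} and Lemma~\ref{lem:limit}, it remains to show that the eigensystem $x'$ of a holomorphic cusp form of weight $\omega^j$, with $2j\geq4a+5$, is Galois. Extend its representation to a cuspidal pair $(\tau',\chi_0')$ on $G_2$. We may twist the pair by any Hecke character composed with $\mu$. The character $\chi'_0$ is trivial on the central circles, so $\chi'_{0,y}(z)=(z\bar z)^{s_y}$. The character $\prod|\cdot|^{-s_y}$ is trivial on a subgroup of finite index of the units of $F$. So after a twist, $\chi_0'$ and $\omega_{\tau'}$ have finite order. Given $p'\notin S$, a further twist of finite order makes $\tau'$ unramified above $p'$, and then $\chi_0'$ is unramified at the split places above $p'$. Now Proposition~\ref{prop:hol} applies to $\tau'$. Twisting its Galois representation by $\chi_0'^{-1}$ gives one that matches $x'$ at almost all $w$, including those above $p'$. As $p'$ varies these representations are element-conjugate, so $x'$ is Galois.
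\end{proof}

\section{Transfer from $\GSO_{2n}$ to $\GSp_{2n}$}\label{s:transfer}

We recall what we need from the trace formula. Let $X$ be a product of quasi-split even special orthogonal groups and at most one symplectic group. The elliptic endoscopic groups of $G(X)$ have the form $G(X')$, where $X'$ is an elliptic endoscopic group of $X$. The elliptic endoscopic data of $\GSp_{2n}$ twisted by the character $\delta\circ\simil$ are the groups
\begin{equation}\label{eq:Ha}
H_a=G(\Sp_{2a}\times\SO_{2n-2a}^{E/F}),\qquad0\le a\le n,
\end{equation}
where $a=n$ occurs only if $E=F$, and $a=n-1$ only if $E\ne F$. For all this see \cite[\S2.1]{Xu}. For $H_0$ we use the embedding $\xi$. For the other groups we lift the standard embeddings ${}^LX'\to{}^LX$ by Tate's theorem, as in Lemma~\ref{lem:formal}(ii). The lifts are the identity on scalars, and can be taken unramified above $p$ when $X'$ is.

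Let $G$ be an inner twist of $G(X)$, unramified above $p$. After a twist by a power of $|\simil|$, our representations are trivial on the central $\R_{>0}$. For a family $\fc$ at $p$, let $I^G_\fc$ be the part of the discrete part of the trace formula that belongs to $\fc$. We take the unit of the spherical Hecke algebra at the places above $p$. The stabilization \cite[X.8.1]{MW} reads
\begin{equation}\label{eq:stab}
I^G_\fc(f)=\sum_H\iota(G,H)\sum_{\fc'\mapsto\fc}S^H_{\fc'}(f^H),
\end{equation}
where $H$ runs over the elliptic endoscopic data unramified above $p$, the constants $\iota(G,H)$ are positive, and the distributions $S^H_{\fc'}$ are stable. The same holds for $\GSp_{2n}$ twisted by $\delta\circ\simil$. Compare \cite[Lem.~3.3.1]{Art13}. To separate the Satake parameters above $p$, even for small $p$, one uses the fundamental lemma for the whole spherical Hecke algebra \cite{Hal,LMW}, and the vanishing of the transfer of spherical functions to ramified data \cite[Prop.~7.5]{Kot86}.

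If $I^G_\fc\ne0$ then $\fc$ is the family of an automorphic representation. If the $\nu_y$ are regular, then the untwisted $I^G_\fc$ is the trace on the $\fc$-part of the discrete spectrum. Indeed the terms for proper Levi subgroups involve representations fixed by a nontrivial Weyl element, and these have singular infinitesimal character. The next lemma is a support argument of the kind used in \cite[\S3.4]{Art13} and \cite{Shi}.

\begin{lemma}\label{lem:support}
Let $\fc$ be a family at $p$ for $G(X)$ satisfying (int). Suppose that $\fc$ is automorphic or that $S^{G(X)}_\fc\ne0$. Then $\fc$ is the image of the family of a cuspidal representation, unramified above $p$, of a group
$$
\prod_j\GL_{m_j}\times\prod_iGY_i,
$$
where $\prod\GL_{m_j}\times\prod Y_i$ is a Levi subgroup of an iterated elliptic endoscopic group of $X$. The factors on the groups $GY_i$ satisfy (int). If they are $K$-Galois, then $\fc$ is Galois.
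\end{lemma}

\begin{proof}
If $S^{G(X)}_\fc\ne0$, then by \eqref{eq:stab} either $\fc$ is automorphic, or $S^H_{\fc'}\ne0$ for a proper $H$ and some $\fc'\mapsto\fc$. By induction on the dimension, $\fc$ comes from an automorphic representation of $G(X')$ for an iterated endoscopic group $X'$. Pass to its cuspidal support on $\prod\GL_{m_j}\times G(\prod Y_i)$, and extend the last factor to $\prod GY_i$.

Up to signs, the coordinates $a_1,\dots,a_n$ are distributed among the factors. So the factors on $GY_i$ satisfy (int), and those on $\GL_{m_j}$ are regular and $L$-algebraic. The resulting map of $L$-groups multiplies the scalars of the factors dual to the $GY_i$. Given pairs $(\chi_i,\rho_i)$ for these factors, take $\chi=\prod\chi_i$, and take for $\rho$ the image of the product of the $\rho_i$ and the Galois representations of the $\GL_{m_j}$-factors.
\end{proof}

For $n\geq0$, let $\mathrm P(n)$ be the following assertion: \emph{for every $E$, every cuspidal representation of $\GSO_{2n}^{E/F}(\A_F)$ satisfying (int) is $K$-Galois.} Lemma~\ref{lem:formal}(iv) gives $\mathrm P(0)$ and $\mathrm P(1)$.

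\begin{proposition}\label{prop:transfer}
Let $n\ge2$ and assume $\mathrm P(b)$ for $b<n$. Let $\pi$ be a cuspidal representation of $\GSO_{2n}^{E/F}(\A_F)$ satisfying (int) and (sgn). Then $\xi\fc(\pi)$ is $K$-Galois.
\end{proposition}

\begin{proof}
Fix $p\notin\Sbad(\pi)$. Write $H=\GSO_{2n}^{E/F}$, $G=\GSp_{2n}$ and $\fc=\xi\fc(\pi)$.

\emph{Step 1: a positive stable character.} Suppose that some family $\fc'\mapsto\fc$ of $H$ comes from a nonzero stable term on a proper endoscopic group of $H$. Then $\fc'$, and hence $\fc$, is Galois by Lemma~\ref{lem:support} and the induction hypothesis. So we may assume that $I^H_{\fc'}=S^H_{\fc'}$ for all $\fc'\mapsto\fc$.

Choose a finite set $S$ of places, containing the infinite ones and none above $p$, outside which $H$ and $\pi$ are unramified. Take unit functions outside $S$. Then
$$
\Theta=\sum_{\fc'\mapsto\fc}S^H_{\fc'}=\sum_{\fc'\mapsto\fc}I^H_{\fc'}
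$$
is a stable distribution on $H(F_S)$. It is a sum of irreducible characters with positive coefficients, and $\pi_S$ occurs in it. All representations that contribute have the same Arthur parameter $\psi$ and the same central character as $\pi$. Since local packets are finite, they have finitely many possible components at $S$, so the sum is finite.

\emph{Step 2: its transfer.} By the Weyl integration formula, $f\mapsto\Theta(f^H)$ is given by a function $\Theta^G$ on the strongly regular elements of $G(F_S)$. Up to a nonzero factor depending only on the stable class of $g$, we have $\Theta^G(g)=\sum_\gamma\Delta(\gamma,g)\Theta(\gamma)$, summed over the stable classes $\gamma$ that match $g$.

Take $g\in\Sp_{2n}(F_S)$. Then $\gamma$ lies in $\SO_{2n}^{E/F}(F_S)$ and has the same eigenvalues as $g$. So the matching classes form at most one orbit under $\{1,\theta\}^S$. On these elements $\Delta$ is the transfer factor for the endoscopic group $\SO_{2n}^{E/F}$ of $\Sp_{2n}$ \cite[\S3]{Xu}. It is unchanged when $\gamma_v$ is replaced by $\theta\gamma_v$, as one sees from the formula in \cite{Wal}. Hence, up to such a nonzero factor,
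\begin{equation}\label{eq:transfer}
\Theta^G(g)=\Delta(\gamma,g)\,\Theta^+(\gamma),\qquad\Theta^+=\sum_{\alpha\in\{1,\theta\}^S}\Theta\circ\alpha.
\end{equation}
On $\SO_{2n}^{E/F}(F_S)$, the function $\Theta^+$ is the character of a nonzero representation of finite length. Every sufficiently regular $\gamma$ matches some $g$, because $\Sp_{2n}$ is quasi-split. Thus $\Theta^G\ne0$.

Suppose that $E=F$. We claim that $\Theta^G$ is then not stable. Fix a real place $y$. By Lemma~\ref{lem:fund} and linear independence of characters at the other places, we can choose $\gamma$ with $\Theta^+(\gamma)\ne0$ and with $\gamma_y$ in a fundamental torus $T$. As $n\ge2$, the torus $T$ has a direct factor $\UU(1)$. So the endoscopic element $-1\in\widehat T$ defines a nontrivial character of $H^1(\R,T)$. Therefore $\Delta(\gamma,g)$ takes opposite values on two stably conjugate elements $g$, and the claim follows from \eqref{eq:transfer}.

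\emph{Step 3: comparison.} Apply \eqref{eq:stab} to $G$ twisted by $\delta\circ\simil$. The term of $H_0=H$ in \eqref{eq:Ha} is a nonzero multiple of $\Theta^G$. The term of $H_n$ is absent if $E\ne F$ and stable if $E=F$. By Step~2, the sum of these two terms is not zero. So either $\fc$ is automorphic on $G$, or it comes from a nonzero stable term on some $H_a$ with $0<a<n$.

In both cases Lemma~\ref{lem:support} applies. Among the $Y_i$ there is one symplectic group, possibly trivial, and the orthogonal ones have rank less than $n$. By the induction hypothesis and Proposition~\ref{prop:sing}, it remains to check (sgn) for the cuspidal representation $\tau$ on the symplectic factor.

Transfer all factors to general linear groups and compare Satake parameters. By the theorem of Jacquet and Shalika, a quadratic twist $\psi'$ of the parameter of $\tau$ is an isobaric summand of $\psi\boxplus\delta$. Suppose that $\psi'_u$ has three terms at $y$. Then $\psi_u\ne0$. By (sgn) for $\pi$, the characters in the $L$-parameter of $\psi\boxplus\delta$ at $y$ are
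$$
1,\qquad\mathrm{sgn},\qquad\varepsilon|\cdot|^i\quad(|i|<k).
$$
So the three terms of $\psi'_u$ have characters $1$, $\mathrm{sgn}$ and $\varepsilon$, and a term of dimension greater than one must have character $\varepsilon$. Thus $\psi'_u=\varepsilon[2k'-1]\oplus1\oplus\mathrm{sgn}$. This shape is preserved by quadratic twists, so $\tau$ satisfies (sgn).
\end{proof}

\section{Separating the half-spin representations}\label{s:separate}

The map $\xi$ identifies a class with its image under $\theta$. We recover the class itself from the quadratic twists, using the fact that $\theta$ does not fix the centre $Z$.

\begin{proposition}\label{prop:separate}
Let $\pi$ be a cuspidal representation of $\GSO_{2n}^{E/F}(\A_F)$. Suppose that $\xi\fc(\pi\otimes\tilde\eta)$ is $K$-Galois for every totally even character $\eta\colon\Gamma_F\to\{\pm1\}$ and every lift $\tilde\eta$. Then $\pi$ is $K$-Galois.
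\end{proposition}

\begin{proof}
Fix $p\notin\Sbad(\pi)$ and an adapted $\chi$ unramified above $p$. It is adapted to all the twists. Write $c_w=\chi(\varpi_w)c(\pi_v)$. Call $w$ \emph{good} if it is one of the places of Lemma~\ref{lem:formal}(i) for $\pi$ and $\chi$. For each $\tilde\eta$ we have $R_\eta\colon\Gamma_K\to\GSpin_{2n+1}$ whose Frobenius class is $\tilde\eta(\Frob_w)c_w$ at each good $w$ such that $\tilde\eta$ is unramified above its residue characteristic. For $\eta=1$ we take $\tilde\eta=1$.

\emph{Step 1: reduction to $\GPin_{2n}$.} Let $\eta$ be nontrivial on $\Gamma_K$. Comparing traces gives
$$
\std R_\eta\oplus\eta\delta\simeq(\eta\otimes\std R_1)\oplus\delta.
$$
So both $\std R_\eta$ and $\std R_1$ contain $\delta$. The $\delta$-isotypic subspace is nondegenerate, so it contains a non-isotropic line. After conjugation, $R_\eta$ and $R_1$ therefore take values in $\GPin_{2n}$, and map to its component group by $\delta$. Put $\rho_\eta=\tilde\eta^{-1}R_\eta$, which is a homomorphism. Write $\eta(w)$ for $\eta(\Frob_w)$. At the places above, Lemma~\ref{lem:conj}(ii) and the identity $\theta(\tilde\eta)=\eta\tilde\eta$ give $\rho_\eta(\Frob_w)_{\sesi}\sim c_w$ if $\delta(w)=-1$, and
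\begin{equation}\label{eq:two}
\rho_\eta(\Frob_w)_{\sesi}\sim c_w\quad\text{or}\quad\rho_\eta(\Frob_w)_{\sesi}\sim\eta(w)\,\theta(c_w)\qquad\text{if }\delta(w)=1.
\end{equation}
In particular
\begin{equation}\label{eq:D}
D(\rho_\eta(\Frob_w))=D(c_w)\qquad\text{if }\delta(w)=1\text{ and }\eta(w)=-1.
\end{equation}

\emph{Step 2: the choice of $\rho$.} Fix a good place $w_0$, with inertia group $I$, and a totally even $\eta$ that is ramified at $w_0$. Then $\rho_1$ and $\delta$ are trivial on $I$. The representations $\rho_\eta$ and $\rho_1$ are isomorphic under $\std$ and have the same spinor norm. So after conjugating $\rho_1$ in $\GPin_{2n}$ we have $\rho_\eta=\beta\rho_1$ for a scalar character $\beta$ with $\beta^2=1$. Conjugating both $R_\eta$ and $R_1$ by $\vartheta$ replaces $\beta$ by $\eta\beta$. As $w_0$ is odd, $I$ has only one nontrivial quadratic character. We can therefore arrange that $\beta$ is trivial on $I$. Put $\rho=\rho_\eta$, so that $\rho$ is trivial on $I$.

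By \eqref{eq:two} and Chebotarev's theorem, $\rho(\gamma)_{\sesi}$ and $\rho_1(\gamma)_{\sesi}$ are $\GPin_{2n}$-conjugate for $\gamma\in\ker\delta\cap\ker\eta$. Multiplying $\gamma$ by an element of $I$ can change $\eta(\gamma)$, but changes neither $\rho(\gamma)$ nor $\rho_1(\gamma)$. So they are $\GPin_{2n}$-conjugate for all $\gamma\in\ker\delta$. Hence $\rho$ is unramified at every good $w$, and $\rho(\Frob_w)_{\sesi}$ is conjugate to $c_w$ or $\theta(c_w)$ when $\delta(w)=1$. When $\delta(w)=-1$ it is conjugate to $\pm c_w\sim c_w$.

\emph{Step 3: the sign of $D$.} Let $w$ be good with $\delta(w)=1$. Choose a totally even $\eta'$ with $\eta'(w)=-1$, and a lift that is unramified above the residue characteristics of $w$ and $w_0$. By \eqref{eq:D} and Chebotarev's theorem, $D\circ\rho=D\circ\rho_{\eta'}$ on the set where $\delta=1$ and $\eta=\eta'=-1$. Both functions, as well as $\delta$ and $\eta'$, are invariant under multiplication by $I$, and $\eta$ is not. So the equality holds wherever $\delta=1$ and $\eta'=-1$. In particular
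$$
D(\rho(\Frob_w))=D(\rho_{\eta'}(\Frob_w))=D(c_w).
$$
Lemma~\ref{lem:conj}(ii) now gives $\rho(\Frob_w)_{\sesi}\sim c_w$.
\end{proof}

\section{The main theorem}\label{s:main}

\begin{proposition}\label{prop:all}
Let $G$ be an inner twist of $\GSO_{2n}^{E/F}$. Every cuspidal representation $\pi$ of $G(\A_F)$ satisfying (int) is $K$-Galois, for every $K\in\cK$.
\end{proposition}

\begin{proof}
We first prove $\mathrm P(n)$ for $n\ge2$ by induction. Fix $p\notin\Sbad(\pi)$. By Lemma~\ref{lem:formal} we may twist $\pi$, keeping it unramified above $p$, so that (sgn) holds. Then (sgn) holds for all twists by lifts of totally even characters. Propositions~\ref{prop:transfer} and~\ref{prop:separate} give $\mathrm P(n)$.

For a general inner twist, $I^G_{\fc(\pi)}$ is nonzero because the infinitesimal character is regular. So some term on the right of \eqref{eq:stab} is nonzero. We conclude by Lemma~\ref{lem:support} and the assertions $\mathrm P(b)$ for $b\le n$.
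\end{proof}

We now let $K$ vary. The next lemma is a variant of the usual patching argument \cite{Sor}, which does not require element-conjugate representations to be conjugate.

\begin{lemma}\label{lem:patch}
Let ${}^LG=\widehat G\rtimes\Gal(E/F)$. Let $S$ be a finite set of primes containing $2$, $\ell$ and those ramified in $E$, and let $c_v$ be Satake parameters for the places $v$ not above $S$. Suppose that for each $K\in\cK$ a semisimple $\rho_K$ satisfies \eqref{eq:galois}, with $\chi=1$, at all split places above all primes $p\notin S$ unramified in $K$. Then there is a semisimple $\rho\colon\Gamma_F\to{}^LG(\lql)$, unramified outside $S$, with $\rho(\Frob_v)_{\sesi}\sim c_v$ for all $v$ not above $S$.
\end{lemma}

\begin{proof}
Fix $p_1\notin S$ and $v_1|p_1$. Let $N\subset\Gamma_F$ be the closed normal subgroup generated by inertia at $v_1$. By weak approximation, choose $K\in\cK$ ramified at $v_1$. Then $\Gamma_F=\Gamma_KN$.

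Let $K'\in\cK$ be split at all places above $p_1$. Then $N\subset\ker\rho_{K'}$. By Chebotarev's theorem, $\rho_K$ and $\rho_{K'}$ are element-conjugate on $\Gamma_{KK'}$, so $\rho_K$ is trivial on $N\cap\Gamma_K$. Thus $\rho_K$ extends to a representation $\rho$ of $\Gamma_F$ that is trivial on $N$. It is compatible with the projection to $\Gal(E/F)$ because $N\subset\Gamma_E$.

For every $K'$ as above we have $\Gamma_{K'}=\Gamma_{KK'}N$. So $\rho$ is element-conjugate to $\rho_{K'}$ on all of $\Gamma_{K'}$. Given $p\notin S$, choose $K'$ split at all places above $p$ as well. This gives the assertion at those places.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Under (L-reg), condition (int) holds and $\chi=1$ is adapted. Proposition~\ref{prop:all} and Lemmas~\ref{lem:formal}(i) and~\ref{lem:patch} give $\rho_\pi$ with (A1). The spinor norm, extended trivially to $\Gal(E/F)$, is dual to the inclusion of the centre. So (A2) follows from (A1).

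Suppose that $G$ is quasi-split and that (std-reg) holds. Let $\psi=\boxplus\,\Pi_i[d_i]$ be the parameter of $\pi$. Its cuspidal summands $\Pi_i|\cdot|^j$ are regular, $L$-algebraic and self-dual up to a power of the norm. They have even rank, because $\psi_u=0$ in \eqref{eq:psi}. By (A1), $\std\rho_\pi$ is the sum of their Galois representations.

By \cite[Thm.~2.1.1]{BLGGT} and (A2), $(\pr,\cN)\circ\rho_\pi$ is de Rham above $\ell$, with the predicted Hodge--Tate cocharacters up to $\theta$. By (L-reg) these cocharacters lift through the isogeny $(\pr,\cN)\colon\GSpin_{2n}\to\SO_{2n}\times\Gm$. By \cite{Win}, the restriction to an open subgroup of the decomposition group then has a de Rham lift. Two lifts agree on an open subgroup, which proves (A3).

By \cite{CLH}, a complex conjugation has trace zero on the Galois representation of a regular algebraic cuspidal representation of even rank. So it has trace zero on $\std$, and trace $(0-2n)/2=-n$ on $\mathfrak{so}_{2n}=\bigwedge^2\std$. This proves (A4).
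\end{proof}

\section{Application to $\SO_{2n}$-valued Galois representations}\label{s:SO}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The group $G^\flat$ is the derived group of an inner twist $G$ of $\GSO_{2n}^{E/F}$, and $G/G^\flat=\Gm$. Let $K\in\cK$, and let $p\notin\Sbad(\pi^\flat)\cup\{\ell\}$ be unramified in $K$. Extend $\pi^\flat$ to a cuspidal representation $\pi$ of $G(\A_F)$ that is unramified above $p$. It need not be $L$-algebraic, but it satisfies (int). So Proposition~\ref{prop:all} gives a pair $(\chi,\rho)$.

The map $\pr$ kills scalars and carries $c(\pi_v)$ to $c(\pi^\flat_v)$. Hence $\pr\rho$ satisfies \eqref{eq:galois} for $\pi^\flat$, with $\chi=1$, at almost all split places, including those above $p$. As $p$ varies these representations are element-conjugate. So any one of them satisfies the hypothesis of Lemma~\ref{lem:patch}, and that lemma gives $\rho_{\pi^\flat}$.
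\end{proof}

\end{document}
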